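\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Kh}{\widehat{K}}
\newcommand{\Eh}{\widehat{E}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\col}{\,{:}\,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{The limit of a recursive tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a recursive tower of function fields over $\F_q$. We show that the limit of $F$ lies in an explicit set of rational numbers which accumulates only at zero. If $q=p\ge5$ is prime, the largest possible limit is $2/(p-2)$. If $q=p^{2m+1}$ with $m\ge1$, the largest possible limit is the Bassa--Beelen--Garcia--Stichtenoth bound, apart from at most one further value when $p\ge5$.
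\end{abstract}

\maketitle

\section{Introduction}

Let $k=\F_q$ have characteristic $p$, and let $K$ be a function field of one variable over $k$, with genus $g(K)$ and with $N(K)$ rational places. A \emph{tower} is an infinite separable algebraic extension $F/K$ such that $k$ is algebraically closed in $F$ and $F$ contains a function field of genus at least $2$. As $K'$ grows through the finite subextensions of $F/K$, the quantity $N(K')/[K'\col K]$ decreases and $(g(K')-1)/[K'\col K]$ increases. Hence $N(K')/g(K')$ converges to a number $\lambda(F)$, the \emph{limit} of the tower. Drinfeld and Vl\u adu\c t \cite{DV} proved that $\lambda(F)\le\sqrt q-1$.

We call $F$ \emph{recursive} if there is a $k$-embedding $\sigma\colon F\to F$ such that $K,\sigma K,\sigma^2K,\dots$ generate $F$. The basic example is $F=k(x_0,x_1,\dots)$, where $f(x_n,x_{n+1})=0$ and each $f(x_n,Y)$ is irreducible over $k(x_0,\dots,x_n)$; here $\sigma x_n=x_{n+1}$. The definition also covers correspondences on curves of any genus, and recursions of any depth. It allows $f(x_n,Y)$ to factor, provided that the roots are chosen compatibly with a shift, as they always can be. It does not cover an unrelated choice of factor at each step.

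When $q$ is a square, recursive towers attain the Drinfeld--Vl\u adu\c t bound \cite{GS}. When $q=p^{2m+1}$ with $m\ge1$, Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS} found recursive towers with limit at least
\[
\beta(q):=2\Bigl(\frac1{p^m-1}+\frac1{p^{m+1}-1}\Bigr)^{-1}.
\]
Over prime fields no recursive tower with positive limit was known until Bassa and Ritzenthaler \cite{BR} constructed one with limit at least $2/(p-2)$ for each $p\ge5$. It has been an open problem how much better a recursive tower can be when $q$ is not a square; see \cite{HP} and the survey \cite{Beelen}. We show that these constructions are the best possible, or very nearly so.

\begin{theorem}\label{prime}
If $p\ge5$ is prime, then the largest limit of a recursive tower over $\F_p$ is $2/(p-2)$.
\end{theorem}

\begin{theorem}\label{odd}
Let $F$ be a recursive tower over $\F_q$, where $q=p^{2m+1}$ and $m\ge1$. Then either
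\begin{itemize}
\item $\lambda(F)\le\beta(q)$; or
\item $p\ge5$ and $\lambda(F)=2(q+1-p^{m+1})/(p^{m+1}-2)$.
\end{itemize}
In both cases $\lambda(F)<2p^m$.
\end{theorem}

Class field towers over $\F_p$ have limits at least a constant times $\log p$ \cite{Serre}, so for large $p$ no recursive tower can compete with them. Over $\F_8$, $\F_{27}$ and $\F_{32}$ the largest limits of recursive towers are $3/2$, $16/5$ and $21/5$. Over $\F_{125}$ the largest is $48/7$ or $202/23$. We do not know whether the second alternative in Theorem~\ref{odd} ever occurs.

Both results come from arithmetic constraints on the limit which hold over every finite field.

\begin{theorem}\label{shape}
Let $F$ be a recursive tower over $\F_q$ with limit $\lambda>0$.
\begin{enumerate}
\item There are positive integers $b,c,j$ with $jc<q-1$ and $b\equiv jc\pmod p$ such that
\[
\lambda=\frac{2c}{b(q-1)-c}.
\]
\item If $\lambda>2$, then $\lambda=2(q+1-a)/(a-2)$ for an integer $a>2$ such that $aP>q$, where $P$ is the largest power of $p$ dividing $a$.
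\end{enumerate}
\end{theorem}

For instance, $\sqrt q-1$ corresponds to $a=2\sqrt q$, and $\beta(q)$ to $a=p^m+p^{m+1}$.

Earlier restrictions on recursive towers were of a different kind. Lenstra \cite{Lenstra} showed that a construction of Garcia, Stichtenoth and Thomas cannot be carried out over a prime field. Beelen \cite{Beelen04} and Hallouin and Perret \cite{HP} attached graphs to a tower, and used them to restrict the places which can split. These results give no general upper bound below $\sqrt q-1$.

The paper is arranged as follows. Sections~\ref{sec corr} and~\ref{sec ram} put a recursive tower with positive limit into a standard form. In Section~\ref{sec diff} we find a $\sigma$-invariant differential which vanishes to order $2/\lambda$ at the split points. In Section~\ref{sec prime} we expand it at those points, and prove Theorem~\ref{prime} and the first part of Theorem~\ref{shape}. Section~\ref{sec add} gives a criterion for solving $\sigma\Phi-\Phi=c$, which we apply in Section~\ref{sec odd} to prove the remaining assertions.

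\section{Reduction to a Correspondence}\label{sec corr}

Throughout the paper $F$ is a recursive tower with limit $\lambda>0$, and
\[
\kappa:=2/\lambda.
\]
Write $F_n:=K\cdot\sigma K\cdots\sigma^nK$. Replacing $(K,\sigma)$ by $(F_n,\sigma^r)$, where $1\le r\le n+1$, does not change $F$. We call this \emph{refining} the pair.

\begin{lemma}\label{normal}
We may choose $(K,\sigma)$ so that $F/\sigma K$ is separable and, for some $d\ge2$, we have $[F_n\col\sigma^iK]=d^n$ whenever $0\le i\le n$. If $F/\sigma K$ is already separable, a refinement with $r=1$ achieves this.
\end{lemma}

\begin{proof}
Let $x$ be a separating element of $K$, and write $\sigma x=y^{p^i}$ with $y\in F\setminus F^p$. Since $\sigma F$ is separable over $k(y^{p^i})$, it lies in $F^{p^i}$. Thus $\tau f:=(\sigma f)^{1/p^i}$ defines an endomorphism of $F$. The fields $\tau^nK$ generate $F$, and $F$ is separable over each of them. If $q=p^r$ then $\tau^r$ fixes $k$, so we may replace $(K,\sigma)$ by $(K\cdot\tau K\cdots\tau^{r-1}K,\tau^r)$.

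Next, $[F_{n+1}\col F_n]\le[\sigma F_n\col\sigma F_{n-1}]=[F_n\col F_{n-1}]$. After refining, these degrees have a common value $d\ge2$, and $g(K)\ge2$. Put $d':=[F_1\col\sigma K]$, so that $[F_n\col\sigma^iK]=d^{n-i}d'^{\,i}$. Then $N(F_n)\le\min(d,d')^nN(K)$ and $g(F_n)>\max(d,d')^n$. Since $\lambda>0$, we must have $d=d'$.
\end{proof}

We assume from now on that these conditions hold; they are preserved by refining. They imply that $F_i$ and $\sigma^iF_j$ are linearly disjoint over $\sigma^iK$.

Let $X_n$ be the smooth projective curve over $\kb$ with function field $F_n\kb$, and put $X:=X_0$. The embedding $\sigma^i$ gives a map $\pr_i\colon X_n\to X$, with ramification index $e_i(\xi)$ at a point $\xi$. When $n=1$ we call the two maps $s$ and $t$, and we write $e_s,e_t$ and $d_s,d_t$ for their ramification indices and different exponents. Form a directed graph with vertex set $X(\kb)$, in which each $z\in X_1(\kb)$ is an edge from $s(z)$ to $t(z)$. Each $\xi\in X_n(\kb)$ determines a path $z_1,\dots,z_n$, every path arises in this way, and
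\begin{equation}\label{ratio}
\frac{e_n(\xi)}{e_0(\xi)}=\prod_{i=1}^n\frac{e_t(z_i)}{e_s(z_i)}.
\end{equation}
By a component of the graph we mean a component of the underlying undirected graph.

\begin{definition}
A finite component is \emph{consistent} if it carries a positive function $\ell$ such that $e_s(z)\ell(x)=e_t(z)\ell(y)$ for each of its edges $z\colon x\to y$.
\end{definition}

In that case we can scale $\ell$ to be integer-valued, and then $D=\sum\ell(x)x$ satisfies $s^*D=t^*D$. In a finite inconsistent component, every vertex lies on a closed undirected walk along which the product of the ratios $(e_t/e_s)^{\pm1}$ is different from $1$.

Extend $\sigma$ in any way to a $\kb$-automorphism of an algebraic closure $\overline F$ of $F$.

\begin{lemma}\label{unique}
Let $r\ge1$.
\begin{enumerate}
\item Every element of $\overline F$ fixed by $\sigma^r$ lies in $\kb$.
\item Let $K'$ be a finite extension of $K\kb$. Let $X'$ and $Z'$ be the curves of $K'$ and $K'\cdot\sigma K'\cdots\sigma^rK'$, and let $s',t'\colon Z'\to X'$ be given by the inclusion and by $\sigma^r$. Then $X'$ does not carry two nonzero effective divisors $D_1,D_2$ with disjoint supports and $s'^*D_i=t'^*D_i$.
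\end{enumerate}
In particular, at most one finite component is consistent.
\end{lemma}

\begin{proof}
If $\sigma^rh=h$ and $h\notin\kb$, then all the fields $\sigma^{rn}F_r$ lie in the normal closure of $F_r\kb(h)$ over $\kb(h)$. This is impossible, because $F/K$ is infinite.

Divisor classes of degree zero over $\kb$ are torsion. So in (2) there would be a function $h$ with divisor $n_1D_1-n_2D_2$, where $n_1,n_2>0$. Then $\sigma^rh/h$ is a constant, hence a root of unity, and a power of $h$ contradicts (1).
\end{proof}

\begin{lemma}\label{sum}
Let $C$ be a finite set of vertices such that every edge starting in $C$ ends in $C$. Suppose $\ell\colon C\to[0,\infty)$ satisfies $e_s(z)\ell(x)\le e_t(z)\ell(y)$ for each edge $z\colon x\to y$ starting in $C$. Then equality holds for all these edges, and every edge ending at a vertex $y\in C$ with $\ell(y)>0$ starts in $C$.
\end{lemma}

\begin{proof}
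The sum of $e_s(z)\ell(x)$ over the edges starting in $C$ is $d\sum_C\ell$. So is the sum of $e_t(z)\ell(y)$ over the edges ending in $C$.
\end{proof}

\begin{remark}
Consistency, the passage from a consistent finite set to a function lying in both subfields, and the obstruction coming from cycles are adapted from work of Beals, Wetherell and Zieve on pairs of polynomials \cite[\S\S7--8]{BWZ}. Unramified versions of the last assertion of Lemma~\ref{unique} are due to Hallouin and Perret \cite{HP} and to Krishnamoorthy \cite{Krish}. The equality $d=d'$ is well known; see \cite{HP}.
\end{remark}

\section{Ramification and Splitting}\label{sec ram}

We write $\Kh_\xi$ for the completion of $F_n\kb$ at $\xi\in X_n(\kb)$. For a finite separable extension $L'/L$ of such local fields, let $\delta(L'/L)$ be the different exponent divided by the degree. For an infinite extension we take the supremum over finite subextensions. We will use the standard relations
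\begin{align}
\delta(L''/L)&=\delta(L'/L)+\delta(L''/L')/[L'\col L],\label{trans}\\
\delta(L_1L_2/L)&\le\delta(L_1/L)+\delta(L_2/L).\label{subadd}
\end{align}
Since the residue field is algebraically closed, $\delta(L'/L)\ge1/2$ unless $L'=L$.

Let $x$ be a vertex. Let $L_{x,n}$ be the compositum of $\Kh_x$ with the images of all $K$-embeddings of $F_n$ in a separable closure of $\Kh_x$, and let $L_x:=\bigcup_nL_{x,n}$. For an edge $z\colon x\to y$, linear disjointness gives
\begin{equation}\label{contain}
L_x\supseteq\Kh_zL_y
\end{equation}
inside a separable closure of $\Kh_z$. Put
\[
\rho_n(x):=\sum_{\xi\in X_n(\kb),\ \pr_0\xi=x}\frac{e_0(\xi)}{d^n}\,\delta(\Kh_\xi/\Kh_x).
\]
This increases with $n$ to a limit $\rho(x)$. By the Hurwitz formula, the numbers $\gamma_n:=(2g(F_n)-2)/d^n$ increase to
\[
\gamma:=2g(K)-2+\sum_x\rho(x),
\]
which is finite because $\lambda>0$.

\begin{proposition}\label{rho}
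We have $\delta(L_x/\Kh_x)=\rho(x)$ for every $x$, and $\rho(x)=0$ for all but finitely many $x$. Every edge $z\colon x\to y$ satisfies
\begin{equation}\label{edge}
e_s(z)\rho(x)-d_s(z)=e_t(z)\rho(y)-d_t(z).
\end{equation}
\end{proposition}

\begin{proof}
Put $\eta_i:=\gamma-\gamma_i$. A point $\xi\in X_{i+j}(\kb)$ has an initial part $\xi'\in X_i(\kb)$ and a final part $\xi''\in X_j(\kb)$. By the Hurwitz formula, the differents of the maps $\xi\mapsto\xi'$ and $\xi\mapsto\xi''$ have degrees at most $d^{i+j}\eta_i$ and $d^{i+j}\eta_j$.

Choose $\xi$ with $\pr_i\xi=x$ at random, with probability $e_i(\xi)/d^{i+j}$. Then $\xi'$ occurs with probability $e_i(\xi')/d^i$, and $\xi''$ with probability $e_0(\xi'')/d^j$. Regard all three completions as extensions of $\Kh_x$, and write $\delta(\xi)$ for $\delta(\Kh_\xi/\Kh_x)$, and likewise for $\xi'$ and $\xi''$. By \eqref{trans}, the expected values satisfy
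\[
\mathbb E\bigl(\delta(\xi)-\delta(\xi')\bigr)\le\eta_i,\qquad
\mathbb E\bigl(\delta(\xi)-\delta(\xi'')\bigr)\le\eta_j.
\]
The second inequality, with $j=i$, gives $\mathbb E\,\delta(\xi')\le\rho(x)+\eta_i$.

Now fix $j$. By linear disjointness, $\Kh_{\xi'}L_{x,j}$ is a compositum of $d^j$ extensions of $\Kh_{\xi'}$, among which each $\Kh_\xi$ with $\xi$ above $\xi'$ occurs $[\Kh_\xi\col\Kh_{\xi'}]$ times. Apply \eqref{subadd} over $\Kh_{\xi'}$ and take expected values. We obtain
\[
\rho_j(x)\le\delta(L_{x,j}/\Kh_x)\le\mathbb E\,\delta(\xi')+d^j\eta_i\le\rho(x)+(1+d^j)\eta_i.
\]
Letting $i\to\infty$ and then $j\to\infty$ proves the first assertion. Thus each nonzero value of $\rho$ is at least $1/2$, and the second assertion follows because $\gamma<\infty$.

Finally, \eqref{trans} and \eqref{contain} give
\begin{equation}\label{chain}
e_s(z)\rho(x)-d_s(z)=\delta(L_x/\Kh_z)\ge\delta(\Kh_zL_y/\Kh_z)\ge e_t(z)\rho(y)-d_t(z).
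\end{equation}
The maps $s$ and $t$ have equal degrees, and hence differents of equal degrees. So the two ends of \eqref{chain} have the same sum over all edges, and equality holds throughout.
\end{proof}

For $x\in X(k)$, let $\nu_n(x)$ be $d^{-n}$ times the number of $\xi\in X_n(k)$ with $\pr_0\xi=x$. This decreases to a limit $\nu(x)$, and $\lambda=2\sum_x\nu(x)/\gamma$. Call $x\in X(k)$ \emph{split} if some finite extension of the completion of $K$ at $x$, with residue field $k$, contains the image of every $K$-embedding of $F$ in its separable closure.

\begin{proposition}\label{split}
The set $S:=\{x:\nu(x)>0\}$ is a finite consistent component. Every $x\in S$ is split, and $\nu(x)=1/[L_x\col\Kh_x]$.
\end{proposition}

\begin{proof}
Suppose $\nu(x)>0$. For fixed $j$, at most $d^{n+j}(\nu_n(x)-\nu_{n+j}(x))=o(d^n)$ of the points $\xi\in X_n(k)$ above $x$ fail to split completely in $F_{n+j}$. Also, at most $N(K)d^n/B$ points $\xi\in X_n(k)$ have $e_n(\xi)>B$. Fix $B>N(K)/\nu(x)$. Then for each $j$ there is a rational point $\xi$ above $x$, on some $X_n$, which has $e_n(\xi)\le B$ and splits completely in $F_{n+j}$. At $y=\pr_n\xi$, the Galois closure of $F_j/K$ therefore has residue field $k$ and ramification index at most $B$. Some $y$ occurs for infinitely many $j$, and this $y$ is split.

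By linear disjointness, an edge starting at a split vertex is rational and ends at a split vertex. So the set $C$ of vertices reachable from $y$ is finite and consists of split vertices. By \eqref{contain}, Lemma~\ref{sum} applies to the function $\ell(w):=1/[L_w\col\Kh_w]$ on $C$. Hence $C$ is a consistent component. It contains $x$, and by Lemma~\ref{unique} it does not depend on $x$.

Let $w\in C$. Every point $\xi$ above $w$ is rational and has $e_0(\xi)\le1/\ell(w)$, so $\nu(w)\ge\ell(w)$. In particular $C=S$. Now choose $j$ such that $L_{w',j}=L_{w'}$ for all $w'\in S$. If $\xi\in X_n(k)$ lies above $w$ and splits completely in $F_{n+j}$, then \eqref{ratio} gives $e_0(\xi)\ell(w)=e_n(\xi)\ell(\pr_n\xi)\ge1$. There are at most $\ell(w)d^n$ such points, so $\nu(w)\le\ell(w)$.
\end{proof}

\begin{definition}
The pair $(K,\sigma)$ is \emph{standard} if $\rho$ vanishes outside a finite set $W$ which is a union of components and is disjoint from $S$.
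\end{definition}

\begin{corollary}\label{standard}
There is a recursive tower over $k$ with limit $\lambda$ which is given by a standard pair.
\end{corollary}

\begin{proof}
Let $\Ft$ and $\Ft_n$ be the Galois closures of $F$ and $F_n$ over $K$. Since a split vertex exists, $k$ is algebraically closed in $\Ft$. Propositions~\ref{rho} and~\ref{split} show that $(2g(\Ft_n)-2)/[\Ft_n\col K]\to\gamma$ and $N(\Ft_n)/[\Ft_n\col K]\to\sum\nu(x)$. So every tower between $F$ and $\Ft$ has limit $\lambda$.

Let $W$ be the finite set of $x$ for which $L_x/\Kh_x$ is infinite. It is disjoint from $S$. Consider an edge $z\colon x\to y$. If $y\in W$ then $x\in W$, by \eqref{contain}. If $y\notin W$, then equality in \eqref{chain} forces $L_x=\Kh_zL_y$, so $x\notin W$. Thus $W$ is a union of components.

For large $j$, the extension $\Ft/\Ft_j$ is unramified away from $W$. Linear disjointness gives $\sigma\Ft\subseteq\Ft$. Hence the fields $\sigma^n\Ft_j$ generate a recursive tower between $F$ and $\Ft$. Refine $(\Ft_j,\sigma)$ as in Lemma~\ref{normal}. The resulting pair is standard, with the preimage of $W$ in the role of $W$.
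\end{proof}

From now on $(K,\sigma)$ is standard. Refining preserves this property, again with $W$ replaced by its preimage. By Proposition~\ref{rho}, the maps $s$ and $t$ are unramified at every edge outside $W$. The edges in $S$ are rational, and the components of $W$ are inconsistent by Lemma~\ref{unique}. With $R:=\sum\rho(x)x$, we have
\begin{equation}\label{kappa}
\kappa\cdot\#S=2g(K)-2+\deg R.
\end{equation}

\begin{remark}
The properties supplied by Propositions~\ref{rho} and~\ref{split} were suspected to hold for every recursive tower with positive limit; see \cite{Beelen}, which also describes earlier partial results. For towers which are not recursive, Duursma, Poonen and Zieve \cite{DPZ} showed that $\gamma<\infty$ does not force finite ramification, and that $\sum\nu(x)>0$ does not force any place to split completely.
\end{remark}

\section{An Invariant Differential}\label{sec diff}

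We identify $S$ with the sum of its points. An \emph{$M$-differential} is a nonzero expression $f\,(dx)^M$, where $M\ge1$.

\begin{proposition}\label{theta}
The number $\kappa$ is rational. For some $M$ prime to $p$, there is an $M$-differential $\Theta$ on $X$ with $\sigma\Theta=\Theta$. Every $\sigma$-invariant $M$-differential on $X$ has divisor $M(\kappa S-R)$.
\end{proposition}

\begin{proof}
Let $x\in W$. Applying \eqref{edge} along a closed walk which witnesses inconsistency gives $\rho(x)=r_1\rho(x)+r_2$, with $r_1,r_2\in\Q$ and $r_1\ne1$. So $R$ has rational coefficients, and $\kappa\in\Q$ by \eqref{kappa}.

By \eqref{kappa}, the divisor $\kappa S-R$ has the degree of a canonical divisor. Hence $M(\kappa S-R)$ is the divisor of an $M$-differential $\Theta$, for some $M$. By \eqref{edge}, the pullbacks $s^*\Theta$ and $t^*\Theta$ have the same divisor. Their ratio is a root of unity, so after taking a power we have $\sigma\Theta=\Theta$. If $\Theta'$ is an invariant $M'$-differential, then $\Theta'^M/\Theta^{M'}$ is constant by Lemma~\ref{unique}. This proves the last assertion.

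Finally, choose an invariant $\Theta=f\,(dx)^M$ with $M$ minimal, and suppose $p\mid M$. Then $df/f$ does not depend on the separating element $x$, so it is invariant. If it is nonzero, it contradicts the minimality of $M$. Otherwise $f$ is a $p$-th power, and $\Theta^{1/p}$ does.
\end{proof}

Let $\omega=f^{1/M}dx$ be an $M$-th root of $\Theta$, and let $M'$ be the degree of $f^{1/M}$ over $F\kb$. Then $\omega^{M'}$ is defined over some $F_n\kb$, and $\sigma$ multiplies it by a root of unity. After refining the pair and replacing $\Theta$ by $\omega^{M'}$, we may assume that $M'=M$. We can then choose the extension of $\sigma$ to $\overline F$ so that
\[
\sigma\omega=\omega.
\]

Put $E:=K\kb(f^{1/M})$ and $E_n:=EF_n=E\cdot\sigma E\cdots\sigma^nE$, and let $Y$ and $Y_n$ be the corresponding curves. The pair $(E,\sigma)$ satisfies the degree conditions of Lemma~\ref{normal}, so it has its own graph, to which \eqref{ratio} and Lemma~\ref{sum} apply. Let $S_Y$ and $W_Y$ be the preimages of $S$ and $W$ in $Y$.

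The cover $Y\to X$ is cyclic and tame, and it is unramified outside $S\cup W$. Above $S$ its ramification index is the denominator $M_0$ of $\kappa$, which divides $M$. Hence $s,t\colon Y_1\to Y$ are unramified at every edge outside $W_Y$. By Lemma~\ref{unique}, the components of $W_Y$ are inconsistent.

If $x\in S_Y$ and $\pi$ is a uniformizer at the point of $X$ below $x$, then the completion of $E$ at $x$ is $\Eh_x=\kb((\pi^{1/M_0}))$, and
\[
\omega\in\pi^\kappa\,\kb[[\pi]]^*\,d\pi.
\]
The \emph{order} of an element at such a point will mean its valuation, normalized so that $\pi$ has order $1$. Since $p\nmid M_0$, it makes sense to reduce $\kappa$ modulo powers of $p$. We write $\partial h:=\sigma h-h$.

\begin{remark}
For unramified correspondences, Krishnamoorthy \cite{Krish} obtained an invariant pluricanonical form from a finite component in this way. On modular curves this form is the Hasse invariant. The functional equation used by Lenstra \cite{Lenstra} is a relative of the identity $\sigma\Theta=\Theta$.
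\end{remark}

\section{The Case of Prime Fields}\label{sec prime}

We begin with an additive counterpart of Lemma~\ref{unique}.

\begin{lemma}\label{parts}
For each point $x\notin W_Y$ of $Y$, let $f_x$ be an element of the perfect closure of $\Eh_x$. Suppose that all but finitely many $f_x$ are integral, and that $f_y-f_x$ is integral at $z$ for every edge $z\colon x\to y$ outside $W_Y$. Then every $f_x$ is integral.
\end{lemma}

\begin{proof}
After applying a power of Frobenius, we may assume $f_x\in\Eh_x$. Put $f_x=0$ on $W_Y$. The principal parts of the $f_x$ define a class in $H^1(Y,\mathcal O_Y)$. This class is defined over a finite field, so its orbit under Frobenius is finite. Hence there are $i<j$ and $h\in E$ such that $h$ has the same principal part as $f_x^{p^j}-f_x^{p^i}$ at every $x$. Then $\partial h$ has no poles on $Y_1$, so it is constant, and $\sigma^ph=h$. By Lemma~\ref{unique}, $h$ is constant. Therefore no $f_x$ has a pole.
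\end{proof}

Let $\mu$ be the positive generator of the group $(q-1)\Z+(1+\kappa)\Z$.

\begin{proposition}\label{depth}
There is an integer $j$ with $1\le j<\mu$ and $1+\kappa+j\equiv0\pmod p$.
\end{proposition}

\begin{proof}
An edge $z\colon x\to y$ in $S$ identifies $\Kh_x$ with $\Kh_y$. Say that $j\ge1$ is \emph{attainable} if there are uniformizers $\pi_x\in\Kh_x$, for $x\in S$, such that every such edge satisfies
\[
\pi_y=\zeta_z\pi_x\bigl(1+b_z\pi_x^j+O(\pi_x^{j+1})\bigr)\quad\text{with }\zeta_z\in k^*\text{ and }b_z\in\kb.
\]
Since the edges in $S$ are rational, uniformizers taken from $K$ show that $1$ is attainable.

Suppose $j$ is attainable. At a point $x'\in S_Y$ above $x$, write
\begin{equation}\label{expand}
\omega=\psi_{x'}\Bigl(1+\sum_{i\ge1}w_{x,i}\pi_x^i\Bigr)\frac{d\pi_x}{\pi_x},
\end{equation}
where $\psi_{x'}$ is a constant multiple of $\pi_x^{1+\kappa}$. The $w_{x,i}$ do not depend on the choice of $x'$. Along an edge $x'\to y'$ above $z$, the ratio $\psi_{y'}/\psi_{x'}$ is a constant times $1+(1+\kappa)b_z\pi_x^j+\cdots$. The constant is $1$, because $\sigma\omega=\omega$. Also $(\pi_y/\pi_x)^{q-1}=1+O(\pi_x^j)$.

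Write $-\mu=n_1(q-1)+n_2(1+\kappa)$ with $n_1,n_2\in\Z$, and put $f_{x'}:=\pi_x^{n_1(q-1)}\psi_{x'}^{n_2}$. Then $f_{x'}$ has order $-\mu$, while $f_{y'}-f_{x'}$ has order at least $j-\mu$. Extend this family by zero outside $S_Y$. Lemma~\ref{parts} shows that $j<\mu$.

Now let $j$ be the largest attainable integer, and let $\theta\in\F_p$ be the residue of $1+\kappa+j$. We have $d\pi_y/\pi_y=(1+jb_z\pi_x^j+\cdots)\,d\pi_x/\pi_x$. Comparing the coefficients of $\pi_x^j$ in the expansions \eqref{expand} at $x'$ and $y'$ gives
\[
w_{x,j}=\zeta_z^{\,j}w_{y,j}+\theta b_z.
\]
If $\theta\ne0$, then the uniformizers $\pi_x(1+\theta^{-1}w_{x,j}\pi_x^j)$ show that $j+1$ is attainable. Hence $\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shape}(1)]
Write $q-1=c\mu$ and $1+\kappa=b\mu$, and take $j$ from Proposition~\ref{depth}. Then $jc<q-1$. The identity $c(1+\kappa)=b(q-1)$ gives the formula for $\lambda=2/\kappa$, and its reduction modulo $p$ gives $jc\equiv b$.
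\end{proof}

\begin{proof}[Proof of Theorem~\ref{prime}]
If $q=p$ then $jc$ is the least positive residue of $b$ modulo $p$. So $b\ge c$, and $\lambda\le2/(p-2)$. The towers of \cite{BR} attain this bound.
\end{proof}

\section{An Additive Equation}\label{sec add}

In this section we show that the equation $\partial\Phi=c$, with $c\in E_1$, can be solved whenever it has sufficiently good approximate solutions locally. At the points of $W_Y$ the ramification may be wild, and our approximate solutions will lie in extension fields. Inconsistency lets us bring them back down.

Let $v_x$ be the normalized valuation of $\Eh_x$, extended to a separable closure, and define $v_z$ likewise for an edge $z$.

\begin{definition}
An \emph{$\varepsilon$-solution} for $c\in E_1$ is a family $(f_x)_{x\in W_Y}$, with $f_x$ separable algebraic over $\Eh_x$, such that
\[
v_z(c-f_y+f_x)\ge-\varepsilon
\]
for each edge $z\colon x\to y$ in $W_Y$. This is required for all embeddings of $\Eh_x(f_x)$ and $\Eh_y(f_y)$ in a separable closure of $\Eh_z$ which extend $s^*$ and $t^*$.
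\end{definition}

\begin{lemma}\label{descend}
There is a constant $B$, independent of $c$, such that every $c\in E_1$ with a $1$-solution has a $B$-solution $(a_x)$ in which $a_x\in\Eh_x$.
\end{lemma}

\begin{proof}
Let $(f_x)$ be a $1$-solution. Choose $a_x\in\Eh_x$ so as to minimize the number $D_x:=\max(0,-v_x(f_x-a_x))$. It suffices to bound the $D_x$ independently of $c$.

Fix an edge $z\colon x\to y$, and fix $\theta\in\Eh_z$ whose trace to $\Eh_x$ is $1$. Put $b:=a_y-c\in\Eh_z$. Every conjugate $f$ of $f_x$ over $\Eh_x$ satisfies $v_z(f-b)\ge-1-e_t(z)D_y$. So the same bound holds for $v_z(f_x-\tau b)$, where $\tau$ is any $\Eh_x$-embedding of $\Eh_z$. Since
\[
f_x-\Tr(\theta b)=\sum_\tau\tau(\theta)\,(f_x-\tau b),
\]
we get $e_s(z)D_x\le e_t(z)D_y+B_1$, with $B_1$ independent of $c$. The same argument applies with $s$ and $t$ interchanged.

Each component of $W_Y$ is inconsistent. Following a suitable closed walk through $x$, in the appropriate direction, we obtain $D_x\le rD_x+B_2$, where $r<1$ and $B_2$ are independent of $c$. This bounds $D_x$.
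\end{proof}

\begin{proposition}\label{solve}
Suppose $c\in E_1$ has an $\varepsilon$-solution for every $\varepsilon>0$. For $x\notin W_Y$, let $f_x$ lie in the perfect closure of $\Eh_x$, with $f_x=0$ for all but finitely many $x$. Suppose that $v_z(c-f_y+f_x)\ge0$ for every edge $z\colon x\to y$ outside $W_Y$, with strict inequality for the edges in $S_Y$. Then there is an element $\Phi$ of the perfect closure of $E$ such that $\partial\Phi=c$ and $\Phi-f_x$ is integral for every $x\notin W_Y$.
\end{proposition}

\begin{proof}
By Lemma~\ref{parts}, the second conclusion follows from the first. We may apply a power of Frobenius to $c$ and the $f_x$, so we assume $f_x\in\Eh_x$.

For each $i\ge0$, the element $c^{p^i}$ has a $1$-solution. Let $(a_{x,i})$ be the $B$-solution given by Lemma~\ref{descend}, and put $a_{x,i}:=f_x^{p^i}$ for $x\notin W_Y$. Fix an effective divisor $D$ on $Y$ with $H^1(Y,\mathcal O_Y(D))=0$. Then there is $h_i\in E$ such that the poles of the $h_i-a_{x,i}$ are bounded by $D$. So the poles of $c^{p^i}-\partial h_i$ are bounded by a divisor independent of $i$.

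Thus the classes of the $c^{p^i}$ span a finite-dimensional subspace of $E_1/\partial E$. They are all defined over one finite field, so two of them coincide. After applying a further power of Frobenius, we may assume that
\[
c-c^Q=\partial h
\]
for some $h\in E$ and some power $Q>1$ of $p$. By Lemma~\ref{parts}, $h-f_x+f_x^Q$ is integral for every $x\notin W_Y$.

Choose $\Phi\in\overline F$ with $\Phi-\Phi^Q=h$. Then $\partial\Phi=c+\alpha$ for some $\alpha\in\F_Q$. Let $Y'$ be the curve of $E(\Phi)$. Above $x\in S_Y$, the element $\Phi-f_x$ is a root of $T-T^Q=h-f_x+f_x^Q$. Hence $Y'\to Y$ is unramified above $x$, and $\Phi-f_x$ takes distinct finite values at the points above $x$.

Along an edge lying above $S_Y$ this value increases by $\alpha$, since $c-f_y+f_x$ vanishes there. So it is unchanged along a path of length $p$. Each of its level sets in the preimage of $S_Y$ therefore satisfies the condition in Lemma~\ref{unique}(2), with $r=p$. It follows that only one value occurs. Thus $Y'=Y$ and $\alpha=0$.
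\end{proof}

\section{Non-prime Fields}\label{sec odd}

\begin{proposition}\label{main}
Suppose $\kappa+2\equiv0\pmod p$, and let $P$ be the largest power of $p$ dividing the numerator of $\kappa+2$. Then $\kappa>1/(P-1)$.
\end{proposition}

Equality cannot hold, because $2+1/(P-1)\equiv1\pmod p$. So we assume, until the end of the proof, that
\begin{equation}\label{small}
\kappa<1/(P-1).
\end{equation}
Since $M\kappa$ is a positive integer, this implies $M\ge P$. We will construct primitives of $\omega$ which are invariant modulo higher and higher powers, until we reach a contradiction.

The Galois group of $E/K\kb$ acts on each $E_n$, commutes with $\sigma$, and multiplies $\omega$ by a character $\chi$ of order $M$. We say that a function or differential has \emph{weight} $w\in\Z/M\Z$ if the group acts on it through $\chi^w$. Since $p$ is invertible modulo $M$, this makes sense on perfect closures too, and every element is a sum of components of pure weight. At a point of $S_Y$, a function of weight $1$ in $E$ lies in $\pi^\kappa\kb((\pi))$. The Cartier operator commutes with $\sigma$ and divides weights by $p$, and its kernel consists of the exact differentials. By Lemma~\ref{unique}, every invariant differential on $Y$ lies in $\kb\omega$.

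\begin{definition}
Let $Q$ be a power of $p$ with $p\le Q\le P$. A \emph{primitive of level $Q$} is an element $u\in E$ of weight $1$, with $du=\omega$, such that
\begin{itemize}
\item $\partial u=c^Q$ for some $c\in E_1$; and
\item for each $x\notin W_Y$ there is $h_x\in\Eh_x$ for which $u_x:=u-h_x^Q$ is integral, and lies in $\pi^{1+\kappa}\kb[[\pi]]$ if $x\in S_Y$.
\end{itemize}
\end{definition}

We take $h_x=0$ for all but finitely many $x$. Since $du_x=\omega$, the order of $u_x$ at $x\in S_Y$ is exactly $1+\kappa$. In the next two lemmas $u$ is a primitive of level $Q$, and $c':=dc/\omega\in E_1$.

\begin{lemma}\label{cusps}
The element $c'$ has an $\varepsilon$-solution for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
For $x\in W_Y$, let $\ell(x)$ be the infimum of the products \eqref{ratio} over all paths starting at $x$. Lemma~\ref{sum} applies to $\ell$. The components of $W_Y$ are inconsistent, so $\ell=0$. In particular $L_{\bar x}/\Kh_{\bar x}$ is infinite, where $\bar x\in X(\kb)$ lies below $x$.

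We claim that
\begin{equation}\label{deriv}
v_x(dg/\omega)\ge v_x(g)\quad\text{for all }g\in L_{\bar x}\Eh_x.
\end{equation}
To see this, use the valuation normalized on $\Kh_{\bar x}$. Choose $L\subset L_{\bar x}$, of finite degree $e$ over $\Kh_{\bar x}$, with $g\in L\Eh_x$, and let $\varpi$ be a uniformizer of $L$. By Propositions~\ref{theta} and~\ref{rho}, the valuation of $\varpi\omega/d\varpi$ is
\[
\delta(L/\Kh_{\bar x})-\rho(\bar x)+1/e\le1/e.
\]
Since $L\Eh_x/L$ is tame, the valuation of $\varpi\,dg/d\varpi$ is at least that of $g$. Letting $e\to\infty$ proves \eqref{deriv}.

Since $\ell(x)=0$, there is a point $\xi$ above $x$, on some $Y_n$, at which $v_x(\sigma^nu)\ge-\varepsilon/d$. In the completion at $\xi$, put
\[
h_x:=-(c+\sigma c+\dots+\sigma^{n-1}c),\qquad f_x:=dh_x/\omega.
\]
Then $u-h_x^Q=\sigma^nu$. For an edge $z\colon x\to y$ in $W_Y$ and any choice of embeddings, put $g:=c-h_y+h_x$. This lies in $L_{\bar x}\Eh_x$, by \eqref{contain}. Moreover
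\[
g^Q=(\sigma u-h_y^Q)-(u-h_x^Q),
\]
so $v_z(g)\ge-\varepsilon$. Since $c'-f_y+f_x=dg/\omega$, the result follows from \eqref{deriv}.
\end{proof}

\begin{lemma}\label{roots}
If $\Phi$ lies in the perfect closure of $E$ and $\partial\Phi=c'$, then $\Phi$ lies in
\[
V:=E+\sum_{Q'}\kb\,u^{1/Q'},
\]
where $Q'$ runs over the powers of $p$ with $p\le Q'\le Q$.
\end{lemma}

\begin{proof}
We first show that $V$ contains every $\Psi\in E^{1/Q}$ with $\partial\Psi\in E_1$. Let $Q'$ be the least power of $p$ with $\Psi^{Q'}\in E$, and suppose $Q'>1$. Then $d(\Psi^{Q'})$ is invariant, so it equals $\alpha^{Q'}\omega$ for some $\alpha\in\kb$. Hence $\Psi-\alpha u^{1/Q'}\in E^{p/Q'}$. As $\partial(u^{1/Q'})=c^{Q/Q'}\in E_1$, the claim follows by induction on $Q'$.

It remains to show that $\Phi\in E^{1/Q}$. If not, then some $\Psi=\Phi^{p^i}$ with $i\ge1$ lies in $E^{1/Q}\setminus E^{p/Q}$. Write $\Psi=\Psi_0+\sum\alpha_{Q'}u^{1/Q'}$ with $\Psi_0\in E$; then $\alpha_Q\ne0$. Applying $\partial$ and then $d$ gives $0=\partial(d\Psi_0)+\alpha_Q\,dc$. So $\Phi+d\Psi_0/(\alpha_Q\omega)$ is invariant, hence constant. This gives $\Phi\in E$, a contradiction.
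\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
\emph{Step 1: there is a primitive of level $p$.} The image of $\omega$ under the Cartier operator is invariant and has weight $1/p$. It must be zero, because $M\nmid p-1$. So $\omega=du$, and we may take $u$ of weight $1$. Since $d(\partial u)=0$, the element $\partial u$ is a $p$-th power. We obtain $u_x$ by deleting from the expansion of $u$ the terms whose exponents are divisible by $p$.

\emph{Step 2: a local computation.} Let $u$ be a primitive of level $Q$. For an edge $z\colon x\to y$ outside $W_Y$, put $g:=c-h_y+h_x\in\Eh_z$. Then
\[
g^Q=u_y-u_x\qquad\text{and}\qquad c'-\frac{dh_y}\omega+\frac{dh_x}\omega=\frac{dg}\omega.
\]
If $z$ is outside $S_Y$, then $g$ is integral and $\omega$ has no zero or pole at $z$, so $dg/\omega$ is integral.

Suppose $z$ is in $S_Y$. The exponents occurring in $u_y-u_x$ have the form $\kappa+i$ with $i\ge1$. They are divisible by $Q$, and so is $\kappa+2$. Hence $i\in\{2,2+Q,2+2Q,\dots\}$, and
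\begin{equation}\label{g}
g\in\pi^w\,\kb[[\pi]],\qquad\text{where }w:=(\kappa+2)/Q.
\end{equation}
Note that \eqref{small} gives $w-\kappa>(1+\kappa)/P-\kappa>0$.

\emph{Step 3: if $Q<P$, there is a primitive of level $pQ$.} Here $w\equiv0\pmod p$, so by \eqref{g} the order of $dg/\omega$ at an edge in $S_Y$ is at least $w-\kappa$. By Lemma~\ref{cusps}, we can apply Proposition~\ref{solve} to $c'$ and $f_x:=dh_x/\omega$. We obtain $\Phi$ such that $\partial\Phi=c'$ and each $\Phi-f_x$ is integral. By Lemma~\ref{roots}, $\Phi\in V$.

The weight of $c'$ is $1/Q-1$. This is not the weight of any $u^{1/Q'}$, because $0<Q+Q/Q'-1<P\le M$. So the component of $\Phi$ of weight $1/Q-1$ lies in $E$. It solves the same equation as $\Phi$, so it differs from $\Phi$ by a constant, and we replace $\Phi$ by it.

Now $\partial(\Phi\omega)=dc$, so the image of $\Phi\omega$ under the Cartier operator is invariant. It has weight $1/(pQ)$, and $0<pQ-1<M$, so it is zero. Thus $\Phi\omega=du_1$ for some $u_1\in E$ of weight $1/Q$.

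Put $u':=u-u_1^Q$. This has weight $1$, and $du'=\omega$. Since $d(c-\partial u_1)=0$, the element $\partial u'=(c-\partial u_1)^Q$ is a $pQ$-th power. For $x\notin W_Y$ we have $d(h_x-u_1)=(f_x-\Phi)\omega$. So $h_x-u_1=r_x+h_x'^{\,p}$ with $r_x,h'_x\in\Eh_x$, where $r_x$ is integral, and has order at least $1+\kappa$ if $x\in S_Y$. Then
\[
u'-h_x'^{\,pQ}=u_x+r_x^Q
\]
has the same two properties as $r_x$. If $x\in S_Y$, delete from $h'_x$ the terms whose $pQ$-th powers have exponents outside $\kappa+\Z$. This puts $u'-h_x'^{\,pQ}$ in $\pi^{1+\kappa}\kb[[\pi]]$. Hence $u'$ is a primitive of level $pQ$.

\emph{Step 4: the contradiction.} By Steps 1 and 3 there is a primitive $u$ of level $Q=P$. Now both $w$ and $1+\kappa$ are nonzero modulo $p$. Let $\theta\in\F_p^*$ be the residue of $w/(1+\kappa)$. At an edge $z\colon x\to y$ in $S_Y$ we have $\omega=(1+\kappa)u_x(1+O(\pi))\,d\pi/\pi$. So \eqref{g} shows that
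\[
\frac{dg}\omega-\theta\,\frac g{u_x}
\]
has order at least $w-\kappa>0$. Put $\phi_x:=u_x^{1/P}/u_x$ for $x\in S_Y$. Since $g=u_y^{1/P}-u_x^{1/P}$, we have
\[
\phi_y-\phi_x-\frac g{u_x}=-\,\frac{u_y^{1/P}g^P}{u_xu_y}.
\]
This has order at least $(1+\kappa)/P-\kappa>0$.

We can therefore apply Proposition~\ref{solve} to $c'$, taking $f_x:=dh_x/\omega+\theta\phi_x$ for $x\in S_Y$ and $f_x:=dh_x/\omega$ for the other $x\notin W_Y$. The resulting $\Phi$ lies in $V$, by Lemma~\ref{roots}. Fix $x\in S_Y$. Each $u^{1/Q'}=h_x^{P/Q'}+u_x^{1/Q'}$ is the sum of an element of $\Eh_x$ and an integral element. Hence so is $\Phi$, and since $\Phi-f_x$ is integral, so is $\phi_x$. But the order of $\phi_x$ is $(1+\kappa)(1/P-1)$. This number is negative and has denominator divisible by $p$, whereas all orders of elements of $\Eh_x$ lie in $M_0^{-1}\Z$. This is a contradiction.
\end{proof}

\begin{remark}
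Away from $S_Y\cup W_Y$, the $u_x$ are local coordinates which agree modulo $Q$-th powers. Such systems of coordinates are closely related to Tango structures and to the Frobenius-affine structures studied by Hoshi \cite{Hoshi}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{shape}(2)]
Here $\kappa<1$. In the notation of the proof of part (1), we have $1\le j<\mu\le b\mu=1+\kappa<2$. So $j=b=1$, and hence $\kappa+2\equiv0$ and $c\equiv1\pmod p$. Put $a:=q+1-c$. Then
\[
\kappa=\frac{a-2}{q+1-a}\qquad\text{and}\qquad\kappa+2=\frac{2q-a}c.
\]
Since $(q-1)/2<c<q-1$, we have $2<a<q$. So the power $P$ in Proposition~\ref{main} is the largest power of $p$ dividing $a$. The inequality $\kappa>1/(P-1)$ says that $(a-2)P>q-1$, whence $aP>q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{odd}]
First suppose $\lambda\le2$. We have $\beta(q)>2$ unless $q=8$. If $q=8$, then $\lambda=2c/(7b-c)$ with $c\le6$. Here either $b\ge2$, or $b=1$ and $c\le3$. In both cases $\lambda\le3/2=\beta(8)$.

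Now suppose $\lambda>2$, and take $a$ and $P$ from Theorem~\ref{shape}(2). The limit is a decreasing function of $a$, and $\lambda\le\beta(q)$ exactly when $a\ge p^{m+1}+p^m$. If $P\le p^m$, then $a$ and $q/P$ are multiples of $P$ with $a>q/P$, so
\[
a\ge q/P+P\ge p^{m+1}+p^m.
\]
If $P\ge p^{m+1}$, then either $a\ge2p^{m+1}$ or $a=p^{m+1}$. The Drinfeld--Vl\u adu\c t bound is equivalent to $a\ge2\sqrt q$, so $a=p^{m+1}$ requires $p\ge5$. Finally, $\beta(q)<2p^m$, and for $p\ge5$ the limit corresponding to $a=p^{m+1}$ is also less than $2p^m$.
\end{proof}

\end{document}
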